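\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{claim}{Claim}
\newcommand{\Cc}{\mathscr C}
\newcommand{\Dd}{\mathscr D}
\newcommand{\M}{\mathbb M}
\newcommand{\I}{\mathbb I}
\newcommand{\Fr}{\mathsf F}
\newcommand{\Hs}{\mathsf H}
\newcommand{\Tr}{\mathsf T}
\newcommand{\Hy}{\mathcal H}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Cb}{\operatorname{Cb}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Th}{\operatorname{Th}}
\renewcommand{\phi}{\varphi}

\title{Nowhere denseness meets stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

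\begin{abstract}
\noindent
A class of graphs is \emph{monadically stable} if no first-order formula defines arbitrarily long linear orders in colorings of its members. Transductions of nowhere dense classes have this property, and the \emph{sparsification conjecture} asserts that they are the only examples. This was known for classes of bounded rankwidth, twin-width, or merge-width. We prove the conjecture and disprove its proposed strengthening:
\begin{itemize}
\item Every monadically stable class is a transduction of a nowhere dense class. The sparse encoding is canonical, has almost linear size, is computable in polynomial time, and exists for relational structures of any arity.
\item Some monadically stable class is not transduction-equivalent to any weakly sparse class.
\end{itemize}
Our construction also yields bounded treewidth when the rankwidth is bounded, and it proves the existential positive sparsification conjecture of M\"ahlmann and Siebertz.
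\end{abstract}

\section{Introduction}

Nowhere dense classes \cite{Sparsity} give a robust notion of sparsity, and first-order model checking is fixed-parameter tractable on them \cite{GKS}. Many dense classes inherit this good behavior because they are sparse classes in disguise, as are the squares and the complements of planar graphs. The disguise is formalized by \emph{transductions}: one colors a graph, defines a new edge relation by a fixed first-order formula, and takes an induced subgraph.

Model theory provides an obstruction to being of this form. A class is \emph{monadically dependent} if it does not transduce all graphs, and \emph{monadically stable} if it does not transduce all half-graphs \cite{BS}. Nowhere dense classes are monadically stable \cite{AA}, and hence so are their transductions. Extending a result on linear rankwidth \cite{NORS}, Ne\v set\v ril, Ossona de Mendez, Pilipczuk, Rabinovich, and Siebertz proved a converse for tree-like graphs. Here a class has a \emph{stable edge relation} if some half-graph is not a semi-induced subgraph of any of its members.

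\begin{theorem}[\cite{RMS}]\label{thm:old}
Among classes of bounded rankwidth, having a stable edge relation, being stable, being monadically stable, and being a transduction of a class of bounded treewidth are equivalent properties.
\end{theorem}

They conjectured that every monadically stable class is a transduction of a nowhere dense class \cite[Conjecture 6.1]{RMS}. This is now called the \emph{sparsification conjecture}. Gajarsk\'y, Pilipczuk, and Toru\'nczyk \cite{GPT} proved it for classes of bounded twin-width. Dreier, Gajarsk\'y, and Pilipczuk \cite{DGP} proved it for classes all of whose transductions have linear neighborhood complexity, which covers bounded merge-width. In all these cases the sparse class has bounded expansion. For general monadically stable classes, the best known encodings were \emph{almost} nowhere dense \cite{horizons,DGP}. Their sparsity parameters are bounded by $n^{o(1)}$, which does not rule out arbitrarily large bicliques.

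\paragraph*{Our contribution.}
We prove the sparsification conjecture. Thus bounded rankwidth in Theorem~\ref{thm:old} can be relaxed to monadic dependence, which every transduction of a nowhere dense class satisfies.

\begin{theorem}\label{thm:main}
The following conditions are equivalent for every monadically dependent class of graphs~$\Cc$:
\begin{enumerate}[nosep]
\item $\Cc$ has a stable edge relation;
\item $\Cc$ is stable;
\item $\Cc$ is monadically stable;
\item $\Cc$ is a transduction of a nowhere dense class.
\end{enumerate}
\end{theorem}

The first three conditions are equivalent by \cite[Theorem 1.3]{RMS}, and $4\Rightarrow3$ follows from \cite{AA}. We obtain $3\Rightarrow4$ in a stronger form.

\begin{theorem}\label{thm:canon}
Let $\Cc$ be a monadically stable class of finite structures over a finite relational signature. There is a first-order interpretation $\Hs$, using tuples and quotients but no parameters, that maps each $G\in\Cc$ to a colored graph $\Hs(G)$ with $V(G)\subseteq V(\Hs(G))$ so that:
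\begin{enumerate}[(a),nosep]
\item the class $\{\Hs(G):G\in\Cc\}$ is nowhere dense;
\item the universe and the relations of $G$ are defined in $\Hs(G)$ by fixed first-order formulas;
\item $\Hs(G)$ has $O_{\Cc,\varepsilon}(|V(G)|^{1+\varepsilon})$ vertices, for every $\varepsilon>0$;
\item if $\Cc$ is a class of graphs of bounded rankwidth, then the graphs $\Hs(G)$ have bounded treewidth.
\end{enumerate}
\end{theorem}

Being an interpretation, $\Hs$ respects isomorphisms and is computable in polynomial time, with an exponent depending on $\Cc$. Part (d) recovers the main implication of Theorem~\ref{thm:old} by a different argument.

The same construction settles the \emph{existential positive sparsification conjecture} of M\"ahlmann and Siebertz \cite[Conjecture 1.6]{MS}, who verified it under the width assumptions above. A graph is \emph{reflexive} if it has a loop at every vertex.

\begin{theorem}\label{thm:ep}
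A class of reflexive graphs is monadically stable and co-matching-free if and only if it is an existential positive transduction of a nowhere dense class of reflexive graphs.
\end{theorem}

In the previously known cases, the sparse class can also be transduced from $\Cc$ \cite{DGP}. The \emph{refined} sparsification conjecture \cite[Conjecture 1.3]{MS} (see also \cite{BNOS}) predicts this in general. It states that for every non-trivial transduction-closed property $\mathcal P$, each class with $\mathcal P$ and a stable edge relation is a transduction of a weakly sparse class with $\mathcal P$. We show that this is false, so the interpretation in Theorem~\ref{thm:canon} cannot be replaced by a transduction.

\begin{theorem}\label{thm:counter}
There is a monadically stable class of graphs $\Cc$ such that no weakly sparse class both transduces $\Cc$ and is transducible from $\Cc$. This holds even if transductions may use copying.
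\end{theorem}

One example illustrates both sides. Turn each hyperedge of a hypergraph of large girth into a clique. The natural sparse encoding of the resulting graph is the incidence graph. Its new vertices are \emph{imaginaries}, that is, classes of a definable equivalence relation on tuples. They can far outnumber the original vertices, which puts them out of reach of a transduction. In general, we add only those imaginaries that cannot be split between two independent sets. We show that they always form a nowhere dense graph, and that canonical bases of minimal types supply enough of them to determine the structure.

Our starting point is the forking dichotomy of Baldwin and Shelah \cite{BS,Shelah}, in the form given by Braunfeld and Laskowski \cite{BL1,BL2}; our grids are modeled on their pre-coding configurations. Forking was related to graph connectivity by Ivanov \cite{Ivanov} in the sparse case, and by Przybyszewski and Toru\'nczyk \cite{PT} through flips. Measuring progress by a rank of a stable formula is a standard idea, used in this area in \cite{DEMMPT,DGP}.

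\section{Preliminaries}

\paragraph*{Graphs.}
A class is \emph{nowhere dense} if for every $r$, the $r$-subdivision of some clique is not a subgraph of any of its members. It is \emph{weakly sparse} if it excludes some $K_{t,t}$ as a subgraph. It is \emph{co-matching-free} if there is a bound on the number $n$ for which a member has distinct vertices $a_1,\dots,a_n,b_1,\dots,b_n$ with $a_i$ adjacent to $b_j$ exactly when $i\ne j$.

The \emph{cut-rank} of $A\subseteq V(G)$ is the rank over $\mathbb F_2$ of the adjacency matrix between $A$ and its complement; it is submodular \cite{OS}. A graph has \emph{rankwidth} at most $k$ if its vertices are the leaves of a subcubic tree each edge of which induces a cut of cut-rank at most $k$.

\paragraph*{Transductions.}
A \emph{transduction} $\Tr$ is given by formulas $\nu(x)$ and $\eta(x,y)$ over colored graphs. The set $\Tr(G)$ consists of the graphs whose vertices and edges are defined by $\nu$ and $\eta$ in some coloring of $G$. A class $\Dd$ is a \emph{transduction of} $\Cc$ if $\Dd\subseteq\Tr(\Cc)$ up to isomorphism, for some $\Tr$. The transduction is \emph{existential positive} if its formulas use neither negation nor universal quantifiers.

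Copying is used only in Section~\ref{sec:counter}. A transduction with copying has formulas $\nu_i,\eta_{ij}$ for $i,j\in[p]$, and it defines a graph on a subset of $V(G)\times[p]$. Transductions compose and preserve bounded rankwidth \cite{CE}.

\paragraph*{Frames.}
An \emph{imaginary set} $X$ is given by a formula that defines a partial equivalence relation on $\ell$-tuples. We write $X(G)$ for the set of its classes in a structure $G$, and $[\bar a]$ for the class of $\bar a$. An \emph{$n$-grid} in $X(G)$ consists of a partition of the $\ell$ coordinates into two parts, and tuples $u_1,\dots,u_n$ and $v_1,\dots,v_n$ indexed by the respective parts, such that the $n^2$ classes $[u_iv_j]$ exist and are pairwise distinct. We call $X$ \emph{thin} on a class, or in a structure, if for some $n$ it has no $n$-grid there. The universe itself is thin.

A \emph{frame} $\Fr$ is a finite list of imaginary sets, called \emph{sorts} and including the universe, together with finitely many definable partial unary functions between sorts. It is \emph{thin} if its sorts are. It turns $G$ into a many-sorted structure $\Fr(G)$.

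We draw $\Fr(G)$ as a colored graph $\Hs_\Fr(G)$. Take the disjoint union of the sorts, each with its own color. For each function $f$ and each $e$ in its domain, add a path of length three from $e$ to $f(e)$, whose inner vertices get two colors reserved for $f$. Formulas about $\Fr(G)$ translate to formulas about $\Hs_\Fr(G)$. The translation preserves existential positivity, and it remains valid if loops are added to $\Hs_\Fr(G)$.

\paragraph*{Stability.}
A class of structures is \emph{stable} if for no formula $\phi(\bar x,\bar y)$ do its members contain arbitrarily long sequences with $\phi(\bar a_i,\bar b_j)\Leftrightarrow i\le j$. It is \emph{monadically stable} if all its expansions by finitely many unary predicates are stable. For graphs, this agrees with the definition by transductions \cite{BS}. We write $\Th(\Cc)$ for the set of sentences true throughout $\Cc$.

We use basic stability theory, as in \cite[Chapter 1]{Pillay}. Let $\M$ be a saturated model, of large cardinality, of a complete countable stable theory. Elements are taken from $\M^{\rm eq}$, and those of $\M$ are called \emph{real}. A finite tuple may be coded by one element. Parameter sets are smaller than $\M$, the closures $\acl$ and $\dcl$ are taken in $\M^{\rm eq}$, and \emph{definable} means without parameters. We write $A\perp_CB$ for forking independence and use its usual calculus, including stationarity over algebraically closed sets. We also need the following standard facts.

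\begin{enumerate}[(S1)]
\item \emph{Local character.} A finite tuple is independent from any set over some countable subset of that set.
\item \emph{Canonical bases.} Let $\Cb(a/B)$ be the canonical base of $\tp(a/\acl(B))$. For $C\subseteq\acl(B)$, we have $a\perp_CB$ if and only if $\Cb(a/B)\subseteq\acl(C)$, and then $\Cb(a/C)=\Cb(a/B)$. Moreover, $\Cb(a/B)$ is in the definable closure of every infinite Morley sequence of $\tp(a/\acl(B))$.
\item \emph{Minimal types.} The type $\tp(a/B)$ is \emph{minimal} if $a\notin\acl(B)$ and, for every $C$, either $a\perp_BC$ or $a\in\acl(BC)$. Minimality is preserved by non-forking restriction and by interalgebraicity. If $a\notin\acl(B)$, then $\tp(a/B')$ is minimal for some $B'\supseteq B$, because by (S1) a chain of non-algebraic forking extensions must stop.
\item \emph{Local types.} For a formula $\phi(x,y)$, let $\mathcal D_\phi$ be the closure of the family of sets $\phi(a,\M)$ under pointwise convergence. This is the space of complete $\phi$-types over $\M$. It has finite Cantor--Bendixson rank, and its members are uniformly definable. So there are a formula $\chi(z,y)$ and an automorphism-invariant set $P_\phi$ of canonical parameters such that $d\mapsto D_d:=\chi(d,\M)$ is a bijection from $P_\phi$ to $\mathcal D_\phi$. We call $d$ the \emph{code} of $D_d$, and we write $\rk(d)$ for the Cantor--Bendixson rank of $D_d$.
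\end{enumerate}

Monadic stability enters only through the next result.

\begin{theorem}[follows from \cite{BS,Shelah,BL1,BL2}]\label{thm:dich}
If $\Cc$ is monadically stable, then each completion of $\Th(\Cc)$ with infinite models is stable. In its saturated model, if $A\perp_CB$ and $c$ is a real element, then $Ac\perp_CB$ or $A\perp_CBc$.
\end{theorem}

Indeed, the hereditary closure of $\Cc$ is stable, so its theory is monadically stable by \cite[Theorem 1.1]{BL2}. By \cite[Theorem 1.1]{BL1}, the dichotomy holds when $C$ is a model and $A,B$ are finite real tuples; over models, non-forking is finite satisfiability. For the general form, replace $C$ by a model independent from $ABc$ over $C$, use finite character, and replace $A,B$ by independently chosen real representatives.

\section{Nowhere denseness meets stability}\label{sec:main}

In this section we prove parts (a)--(c) of Theorem~\ref{thm:canon}, and with them Theorem~\ref{thm:main}. Fix a monadically stable class $\Cc$. Throughout, $\M$ is a saturated model of a completion of $\Th(\Cc)$ with infinite models.

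\subsection{The toolbox}

\paragraph*{Indecomposable sets.}
We single out the sets that behave like real elements in Theorem~\ref{thm:dich}.

\begin{definition}
A set $W\subseteq\M^{\rm eq}$ is \emph{indecomposable} if $A\perp_CB$ always implies $AW\perp_CB$ or $A\perp_CBW$. An element or a tuple is indecomposable if the set of its entries is. We write $\I$ for the set of indecomposable elements. Two elements are \emph{linked} if they form an indecomposable set, and a \emph{walk} is a finite sequence whose consecutive elements are linked.
\end{definition}

Indecomposability is invariant under automorphisms, and it passes from $W$ to all subsets of $\acl(W)$. Real elements belong to $\I$. We shall also use that
\begin{equation}\label{eq:side}
\text{if } u\perp_Cv \text{ and } e\in\I\cap\acl(uv),\text{ then } e\in\acl(Cu)\text{ or }e\in\acl(Cv).
\end{equation}
Indeed, if $ue\perp_Cv$, then $e\perp_{Cu}v$ and so $e\in\acl(Cu)$. The other case is symmetric.

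\begin{lemma}\label{lem:basic}
Suppose $a\perp_Cb$.
\begin{enumerate}[nosep]
\item No walk from $b$ to $a$ avoids $\acl(C)$.
\item If $c\in\I$ and $a\perp_Cc$, then $a\perp_Cbc$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $b\notin\acl(C)$ be linked to $b'$. As $abb'\perp_Cb$ fails, we have $a\perp_Cbb'$. By induction, a walk from $b$ to $a$ avoiding $\acl(C)$ would give $a\perp_Ca$, that is, $a\in\acl(C)$. This proves (1). For (2), the alternative to the conclusion is $ac\perp_Cb$. Then $a\perp_{Cc}b$, and the conclusion follows by transitivity.
\end{proof}

\begin{lemma}\label{lem:array}
For all finite tuples $(u_i)_{i<\omega_1}$ and $(v_j)_{j<\omega_2}$ there are a countable set $C$ and a set $J\subseteq\omega_2$ of size $\aleph_2$ such that $u_i\perp_Cv_j$ for all $i<\omega_1$ and $j\in J$.
\end{lemma}
\begin{proof}
By (S1), each $v_j$ is independent from $\{u_i:i<\omega_1\}$ over $\{u_i:i<\alpha_j\}$ for some $\alpha_j<\omega_1$. Some value of $\alpha_j$ occurs $\aleph_2$ times.
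\end{proof}

The next lemma shows that indecomposability is always witnessed by a first-order condition. This is what will let us return to finite structures.

\begin{lemma}\label{lem:thin}
An element is indecomposable if and only if it belongs to a thin definable set.
\end{lemma}
\begin{proof}
Let $e=[\bar a]$ belong to a thin set $X$, and let $A\perp_CB$. We may assume $C=\acl(C)$. Adding the entries of $\bar a$ one at a time by Theorem~\ref{thm:dich}, we split $\bar a$ into $u$ and $v$ with $Au\perp_CBv$. It suffices to show that $e$ is algebraic over $Cu$ or over $Cv$, so suppose it is not.

Take conjugates $u_i$ of $u$ and $v_j$ of $v$ over $C$, for $i,j<\omega$, that are jointly independent over $C$. By stationarity, $u_iv_j$ is conjugate to $uv$ over $C$. Hence $e_{ij}=[u_iv_j]$ lies in $X$ and is algebraic over neither $Cu_i$ nor $Cv_j$. If $e_{ij}=e_{i'j'}$ with $i\neq i'$, then $u_i\perp_{Cv_j}u_{i'}v_{j'}$ gives $e_{ij}\in\acl(Cv_j)$, a contradiction. The case $j\ne j'$ is symmetric. So $X$ has an infinite grid, which is impossible.

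Conversely, suppose that $e\in\I$ lies in no thin definable set. There are finitely many partitions of the coordinates, so one of them gives arbitrarily large grids in every definable set containing $e$. By saturation, there are $(u_i)_{i<\omega_1}$ and $(v_j)_{j<\omega_2}$ such that the $e_{ij}=[u_iv_j]$ are pairwise distinct conjugates of $e$. Take $C$ and $J$ from Lemma~\ref{lem:array}. The set $\bigcup_i\acl(Cu_i)$ has size at most $\aleph_1$, so for some $j\in J$ it contains no $e_{ij}$. As $\acl(Cv_j)$ is countable, it misses $e_{ij}$ for some $i$. This contradicts \eqref{eq:side}.
\end{proof}

\begin{lemma}\label{lem:nd}
If a frame $\Fr$ is thin on $\Cc$, then $\{\Hs_\Fr(G):G\in\Cc\}$ is nowhere dense.
\end{lemma}
\begin{proof}
Otherwise, for some $r$ these graphs contain $r$-subdivisions of all finite bicliques. By compactness we can choose $\M$ so that $\Hs_\Fr(\M)$ contains the $r$-subdivision of $K_{\aleph_1,\aleph_2}$.

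Give each vertex of $\Hs_\Fr(\M)$ a value in $\M^{\rm eq}$. An element of a sort is its own value, and the inner vertices of the path from $e$ to $f(e)$ have value $e$. All values are indecomposable by Lemma~\ref{lem:thin}. The values of adjacent vertices are linked, because one is definable from the other.

Apply Lemma~\ref{lem:array} to the values of the branch vertices. The subdivision has uncountably many disjoint paths from the first side to the vertices indexed by $J$, whereas only countably many vertices have a value in $\acl(C)$. So one of these paths yields a walk that contradicts Lemma~\ref{lem:basic}(1).
\end{proof}

\paragraph*{Supports.}
It remains to show that there are enough indecomposable elements. Call an algebraically closed set $S$ a \emph{support} of $a$ if $\tp(a/S)$ is minimal and $S\cup\{a\}$ is indecomposable. The following lemma is the key step.

\begin{lemma}\label{lem:support}
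If $a\in\I$ and $\tp(a/B)$ is minimal, then $S=\acl(\Cb(a/B))$ is a support of $a$, and $a\perp_SB$. Consequently, whenever $a\in\I\setminus\acl(B)$, there is a support $S$ of $a$ with $a\perp_SB$.
\end{lemma}
\begin{proof}
By (S2) and (S3), we have $a\perp_SB$ and $\tp(a/S)$ is minimal. Let $A_1\perp_CA_2$. Take an infinite Morley sequence of $\tp(a/S)$. Its terms are indecomposable, so we can add them one at a time to $A_1$ or $A_2$ while preserving independence over $C$. One side, say the first, receives infinitely many terms. By finite character and (S2), we get $A_1S\perp_CA_2$.

Now add $a$. If $A_1Sa\perp_CA_2$, we are done. Otherwise $A_1S\perp_CA_2a$ and $a\notin\acl(C)$. Then $a\perp_CS$, so $a\notin\acl(CS)$, and minimality gives $a\perp_SC$. By (S2),
\[
\Cb(a/B)=\Cb(a/S)=\Cb(a/CS)\subseteq\acl(C).
\]
Hence $S\subseteq\acl(C)$, and therefore $A_1\perp_CA_2Sa$. The last assertion of the lemma follows from (S3).
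\end{proof}

\begin{lemma}\label{lem:step}
Let $S$ be a support of $d\in P_\phi$. There is $d'\in P_\phi\cap S$ with $\rk(d')>\rk(d)$ such that $D_d$ and $D_{d'}$ agree on every $y$ satisfying $d\perp_Sy$. In particular, $d$ and $d'$ are linked.
\end{lemma}
\begin{proof}
Let $D'$ be the set of those $y$ for which $\chi(z,y)$ belongs to the global non-forking extension of $\tp(d/S)$. It is invariant under automorphisms fixing $S$. If $d^*$ is conjugate to $d$ over $S$ and $d^*\perp_SY$, then $D_{d^*}$ and $D'$ agree on $Y$. Such a $d^*$ exists for every finite $Y$, so $D'$ is in the closure of the sets $D_{d^*}$. Thus $D'=D_{d'}$ for some $d'\in P_\phi$, and $d'\in S$ by invariance. No $d^*$ lies in $S$, so $D'$ is an accumulation point of points of rank $\rk(d)$. Hence $\rk(d')>\rk(d)$.
\end{proof}

Over a support, we obtain a converse to Lemma~\ref{lem:basic}(1).

\begin{lemma}\label{lem:walk}
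Let $S$ be a support of $a$, and let $b\in\I$ satisfy $a\not\perp_Sb$. Then some walk from $b$ to $a$ avoids $S$.
\end{lemma}
\begin{proof}
By minimality, $a\in\acl(Sb)$; in particular $b\notin S$. Choose $s\in S$, an integer $n$, and a formula $\phi(y;x,w)$ such that $\phi(b;a,s)$ holds and $\phi$ has at most $n$ solutions $x$ for any $y,w$. Consider $\mathcal D_\phi$, whose members are sets of pairs $(x,w)$. Each member has at most $n$ pairs with a given $w$, since this condition is preserved by pointwise limits. Therefore $(a,s)\in D_d$ implies $a\in\acl(ds)$, and hence $d\notin S$.

Let $d_0$ be the code of $\phi(b;\M)$. It is definable from $b$, so it is linked to $b$, and $(a,s)\in D_{d_0}$. Suppose we have $d_i\in P_\phi\cap\I$ with $(a,s)\in D_{d_i}$. If $d_i\notin\acl(as)$, take a support of $d_i$ over which $d_i$ is independent from $as$. Lemma~\ref{lem:step} gives $d_{i+1}$ of larger rank, linked to $d_i$, with $(a,s)\in D_{d_{i+1}}$.

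As the rank is bounded, we reach some $d_m\in\acl(as)$. Since $\{a,s\}$ is indecomposable, $d_m$ is linked to $a$. The required walk is $b,d_0,\dots,d_m,a$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\paragraph*{Recovering relations: local automorphisms.}
A \emph{local automorphism} is a permutation $\sigma$ of $\I$ such that $\sigma$ and $\sigma^{-1}$ preserve the type of every indecomposable finite tuple. Both maps then send walks to walks.

\begin{lemma}\label{lem:rigid}
A local automorphism $\sigma$ preserves the type of every finite tuple from $\I$.
\end{lemma}
\begin{proof}
Let $S$ be a support of $a$. Then $\sigma$ is elementary on $S\cup\{a\}$, so it agrees there with an automorphism of $\M$. In particular, $\sigma S$ is a support of $\sigma a$.

\begin{claim}
If $S$ is a support of $a$ and $\bar b$ is a tuple from $\I$ with $a\perp_S\bar b$, then $\sigma a\perp_{\sigma S}\sigma\bar b$.
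\end{claim}
\begin{proof}[Proof of the claim]
Otherwise, by Lemma~\ref{lem:basic}(2), we have $\sigma a\not\perp_{\sigma S}\sigma b$ for some entry $b$ of $\bar b$. Lemma~\ref{lem:walk} gives a walk from $\sigma b$ to $\sigma a$ avoiding $\sigma S$. Its preimage under $\sigma$ contradicts Lemma~\ref{lem:basic}(1).
\end{proof}

\begin{claim}
Let $k\ge2$, and let each of $a_1,\dots,a_k\in\I$ be algebraic over the others. Then $a_i$ and $a_j$ are linked for some $i\ne j$.
\end{claim}
\begin{proof}[Proof of the claim]
This is clear if $\bar a\subseteq\acl(a_1)$. Otherwise choose $B$ with $\tp(\bar a/B)$ minimal. Some $a_i$ is outside $\acl(B)$, and by the assumption so is some $a_j$ with $j\ne i$. By minimality, $\bar a$, $a_i$, and $a_j$ are interalgebraic over $B$. So $\tp(a_i/B)$ is minimal, and Lemma~\ref{lem:support} gives a support $S\subseteq\acl(B)$ of $a_i$ with $a_i\perp_SB$.

Since $a_i\in\acl(Ba_j)$, we cannot have $a_i\perp_SBa_j$. As $a_j\in\I$, it follows that $a_ia_j\perp_SB$. Together with $a_j\in\acl(Ba_i)$ this gives $a_j\in\acl(Sa_i)$, so $a_i$ and $a_j$ are linked.
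\end{proof}

Call a variable \emph{bounded} in a formula if, for some $n$, any values of the other variables leave at most $n$ satisfying values for it. We prove that $\phi(\bar a)$ implies $\phi(\sigma\bar a)$ for all formulas $\phi(x_1,\dots,x_k)$ and all $\bar a\in\I^k$. The induction is on $k$, and then on the number of unbounded variables. The case $k=1$ holds by definition, so let $k\ge2$ and assume $\phi(\bar a)$.

Suppose all variables are bounded. By the second claim, some $a_i,a_j$ are linked. The element $e$ coding this pair forms an indecomposable set with $a_i$ and $a_j$, so $\sigma e$ codes $(\sigma a_i,\sigma a_j)$. We merge the two variables into one and apply induction on $k$.

Otherwise write $\phi=\phi(x,\bar y)$ with $x$ unbounded, and write $\bar a=(a,\bar b)$. Take $\chi(z,\bar y)$ and $P_\phi$ from (S4). The bounds for the bounded variables of $\phi$ are preserved by pointwise limits, so they hold in each $D_d$ with $d\in P_\phi$. Conjoining to $\chi$ the statement that $D_z$ obeys these bounds, we may assume that these variables are bounded in $\chi$ as well. We show by downward induction on $\rk(d)$ that
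\begin{equation}\label{eq:ind}
\chi(d,\bar b)\ \Longrightarrow\ \chi(\sigma d,\sigma\bar b)\qquad\text{for all }d\in P_\phi\cap\I.
\end{equation}
Assume $\chi(d,\bar b)$. If $d\in\acl(\bar b)$, choose a formula $\delta(z,\bar y)$ that is true of $(d,\bar b)$ and in which $z$ is bounded. Then $\chi\wedge\delta$ has fewer unbounded variables than $\phi$, and the outer induction applies.

If $d\notin\acl(\bar b)$, take a support $S$ of $d$ with $d\perp_S\bar b$, and take $d'\in S$ from Lemma~\ref{lem:step}. Then $\chi(d',\bar b)$ holds, and so does $\chi(\sigma d',\sigma\bar b)$ by the inner induction. As $\sigma$ agrees with an automorphism on $S\cup\{d\}$, the sets $D_{\sigma d}$ and $D_{\sigma d'}$ agree on every tuple independent from $\sigma d$ over $\sigma S$. By the first claim, $\sigma\bar b$ is such a tuple. This proves \eqref{eq:ind}.

Finally, apply \eqref{eq:ind} to the code $d$ of $\phi(a,\M)$. It is linked to $a$, so $\sigma d$ is the code of $\phi(\sigma a,\M)$. Hence $\phi(\sigma a,\sigma\bar b)$ holds.
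\end{proof}

\paragraph*{Recovering relations: back to finite structures.}
Two applications of compactness turn Lemma~\ref{lem:rigid} into a statement about $\Cc$.

\begin{lemma}\label{lem:frame}
Let $\Fr_0$ be a frame that is thin on $\Cc$, and let $R_1,\dots,R_m$ be definable relations on its sorts. There is a frame $\Fr\supseteq\Fr_0$, thin on $\Cc$, such that each $R_i$ is defined in $\Fr(G)$ by a fixed formula, for all $G\in\Cc$.
\end{lemma}
\begin{proof}
We first find a frame for each completion $T$ of $\Th(\Cc)$. If $T$ has a finite model, then all imaginary sets are thin, and we add each $R_i$ as a sort together with its projections.

Otherwise let $\M\models T$ be saturated. Let $\mathbb S$ be the structure whose sorts are all thin definable subsets of $\M^{\rm eq}$, equipped with all definable partial unary functions between them. By Lemma~\ref{lem:thin}, the union of the sorts is $\I$. An automorphism of $\mathbb S$ commutes with the partial identity maps, so it induces a permutation $\sigma$ of $\I$ that preserves the type of each element. An indecomposable tuple is coded by an element of $\I$, and $\sigma$ commutes with the projections from codes to entries. The same holds for $\sigma^{-1}$, so $\sigma$ is a local automorphism. By Lemma~\ref{lem:rigid}, it preserves each $R_i$.

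The structure $\mathbb S$ is interpreted in $\M$ and has the same cardinality, so it is saturated. Hence tuples with the same type in $\mathbb S$ are conjugate in $\mathbb S$, and $R_i$ is a union of $\mathbb S$-types. Restriction of types from $\M$ to $\mathbb S$ is a continuous surjection of compact Hausdorff spaces. The images of $R_i$ and of its complement are therefore complementary closed sets, so $R_i$ is definable in $\mathbb S$. The defining formulas use finitely many sorts and functions. Adding these to $\Fr_0$ gives a frame $\Fr_T$.

In both cases, one sentence $\theta_T\in T$ states that $\Fr_T$ is well defined, that it has no $n_T$-grid for a suitable $n_T$, and that the chosen formulas define the $R_i$. By compactness, each $G\in\Cc$ satisfies one of finitely many such sentences $\theta_1,\dots,\theta_p$. We may make them mutually exclusive.

Let $\Fr$ be the union of the corresponding frames over $\Fr_0$, where the new sorts and functions of the $j$th frame are made empty unless $\theta_j$ holds. For each $j$, add also a copy of the universe that is empty unless $\theta_j$ holds. Then $\Fr$ is thin on $\Cc$, and a formula over $\Fr(G)$ can detect $j$ and apply the corresponding definition.
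\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:canon}(a)--(c) and Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:frame} to the frame consisting of the universe alone and to the relations of the signature. Let $\Fr$ be the result, and put $\Hs=\Hs_\Fr$. Then (b) holds, and (a) follows from Lemma~\ref{lem:nd}. Together they give the implication $3\Rightarrow4$ of Theorem~\ref{thm:main}.

For (c), apply Lemma~\ref{lem:frame} again, now to $\Fr$ and to the relations $e=[\bar a]$ for its sorts. We obtain a nowhere dense class of colored graphs in which, by a fixed formula, distinct elements of a sort define distinct sets of tuples over $V(G)$. By a theorem of Pilipczuk, Siebertz, and Toru\'nczyk \cite{PST}, for a fixed formula $\psi(x,\bar y)$ on a nowhere dense class and a non-empty vertex set $A$, there are only $O_\varepsilon(|A|^{1+\varepsilon})$ sets of the form $\{\bar a\in A^{|\bar y|}:\psi(e,\bar a)\}$, where $e$ is a vertex. (Colors can be encoded by pendant leaves.) Taking $A=V(G)$ bounds the size of each sort of $\Fr(G)$, and hence of $\Hs(G)$.
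\end{proof}

\section{Some consequences of the construction}

\paragraph*{Bounded rankwidth.}
We show that no extra care is needed to obtain bounded treewidth: every thin frame does it.

\begin{proof}[Proof of Theorem~\ref{thm:canon}(d)]
Let the graphs in $\Cc$ have rankwidth at most $k$, and let $\Gamma(G)$ be the Gaifman graph of $\Fr(G)$. Since $\Hs(G)$ arises from $\Gamma(G)$ by adding loops and parallel edges and subdividing, it suffices to bound the treewidth of $\Gamma(G)$.

Suppose it is unbounded. Then the graphs $\Gamma(G)$ contain arbitrarily large sets $W$ in which any two disjoint subsets of equal size $w$ are joined by $w$ disjoint paths \cite{Reed}. Choose a representative tuple for each element of $W$. Passing to a subset, we may assume that $W$ lies in one fixed sort of arity $\ell$, and that each coordinate is either constant or injective on $W$. Let $K$ be the set of constant values. Split $W$ into halves $W_1$ and $W_2$.

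For each ordered pair $(i,j)$ of injective coordinates in turn, choose an edge of the rank decomposition that has at least a third of the $i$th coordinates of $W_1$ on each side. One side contains at least half of the $j$th coordinates of $W_2$; let $A_{ij}$ be the other side. Keep only the elements of $W_1$ whose $i$th coordinate is in $A_{ij}$, and the elements of $W_2$ whose $j$th coordinate is not.

Put $A=\bigcup_i\bigcap_jA_{ij}$ and $B=V(G)\setminus A$. By submodularity, $A$ has cut-rank at most $\ell^2k$. The representatives of $W_1$ lie in $A\cup K$, those of $W_2$ lie in $B\cup K$, and both sets are still arbitrarily large.

Obtain $G^*$ from $G$ by deleting the edges between $A$ and $B$, coloring each vertex by its side and by its former neighborhood on the other side, and giving each vertex of $K$ a private color. This uses boundedly many colors. Take a sequence of such graphs with $|W_1|,|W_2|\to\infty$ and with a fixed adjacency pattern between the color classes. Then $G$ is defined in $G^*$ by a fixed formula, so $\Fr$ can be read as a thin frame on the graphs $G^*$. These form a monadically stable class, being defined in colorings of graphs from $\Cc$. Let $\M$ be a saturated model of the theory of their non-principal ultraproduct.

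The structure $\M$ is the disjoint union of its definable parts $A$ and $B$. So, for tuples $u$ from $A$ and $v$ from $B$, the types of $u$ and $v$ determine that of $uv$, and hence $u\perp_\emptyset v$. Call an element \emph{left} if it is algebraic over a tuple from $A$, and \emph{right} if it is algebraic over a tuple from $B$. An element that is both lies in $\acl(\emptyset)$. By Lemma~\ref{lem:thin} and \eqref{eq:side}, every vertex of $\Gamma(\M)$ is left or right.

Each of the two properties is a union of definable conditions. By compactness, $\Gamma(\M)$ is covered by a definable set $L$ of left elements and a definable set $R$ of right elements. As $K\subseteq\dcl(\emptyset)$, we may include in $L$ all classes of tuples from $A\cup K$, and in $R$ all classes of tuples from $B\cup K$.

Let $Z$ consist of $L\cap R$ and of all values $f(e)$, for functions $f$ of the frame, such that one of $e,f(e)$ is in $L$ and the other is in $R$. Each element of $Z$ is both left and right. Thus $Z$ is a definable subset of $\acl(\emptyset)$, so it is finite. Moreover, $Z$ meets every path from $L$ to $R$. By \L o\'s's theorem, in infinitely many graphs of the sequence a set of size $|Z|$ meets every path from $W_1$ to $W_2$. This is a contradiction.
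\end{proof}

\paragraph*{Existential positive transductions.}
Without co-matchings, the step in Lemma~\ref{lem:step} can only shrink a neighborhood, so the decoding needs no negation.

\begin{proof}[Proof of Theorem~\ref{thm:ep}]
The implication from right to left is \cite[Theorem 1.8]{MS}. For the other one, let $\Cc$ be monadically stable, reflexive, and co-matching-free. Work in $\M$ with $\phi=E(x,y)$.

There is a bound on the length of sequences with $E(a_i,b_j)\Leftrightarrow i\ne j$. Indeed, the $a_i$ are distinct, the $b_j$ are distinct, and $a_i\neq b_i$ by reflexivity, so a third of the indices gives a co-matching. The same bound applies to sequences with $b_j\in D_{d_i}\Leftrightarrow i\neq j$ and $d_i\in P_\phi$, because each $D_{d_i}$ agrees with a neighborhood on any finite set.

It follows that $D_{d'}\subseteq D_d$ in Lemma~\ref{lem:step}. For suppose $b\in D_{d'}\setminus D_d$, and take independent conjugates $(d_i,b_i)_{i<\omega}$ of $(d,b)$ over $S$. Then $b_i\in D_{d'}\setminus D_{d_i}$. For $i\neq j$ we have $d_i\perp_Sb_j$, and so $b_j\in D_{d_i}$. This contradicts the bound.

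Now let $ab$ be an edge of $\M$, possibly a loop. Start with the code $d_0$ of $N(a)$. As long as $d_i\notin\acl(b)$, apply Lemma~\ref{lem:step} to a support of $d_i$ over which $d_i$ is independent from $b$. We obtain a walk $a,d_0,\dots,d_m,b$ with
\[
N(a)=D_{d_0}\supseteq D_{d_1}\supseteq\dots\supseteq D_{d_m}\ni b.
\]
By Lemma~\ref{lem:thin}, each $d_i$ lies in a thin set $X_i$, and each consecutive pair of the walk lies in a thin set of pairs. Shrink each set of pairs so that all its members have entries in the appropriate sets $X_i$ or in the universe, and satisfy the corresponding relation in the display.

The composition of these sets of pairs contains $(a,b)$ and is contained in $E$. It is defined by an existential positive formula in the frame formed by the above sets and the projections. By compactness, $E$ is a finite union of such compositions. For a completion with a finite model, use $E$ itself as a sort.

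Combine the completions as in Lemma~\ref{lem:frame}, and take the disjunction of the resulting formulas. This is correct because the $j$th formula quantifies over sorts that are empty unless $\theta_j$ holds. The graphs $\Hs_\Fr(G)$ form a nowhere dense class by Lemma~\ref{lem:nd}. It remains to add all loops to them, translate the formula, and symmetrize it by a disjunction.
\end{proof}

\section{Transduction equivalence fails}\label{sec:counter}

In this section we prove Theorem~\ref{thm:counter}, allowing transductions to copy. For a hypergraph $\Hy$, let $G(\Hy)$ be the graph obtained by making each hyperedge a clique. The \emph{girth} of $\Hy$ is half the girth of its incidence graph. We show that a weakly sparse transduction of $G(\Hy)$ must forget many hyperedges, and that a random hypergraph cannot be recovered without them.

We use two standard tools. First, by Gaifman's theorem \cite{Gaifman}, for each transduction there are $\rho$ and $q$ with the following property. In any colored graph, each formula of the transduction is equivalent to a formula of quantifier rank at most $q$ that is \emph{$\rho$-local}: its truth value is unchanged in any induced subgraph containing the $\rho$-balls around its arguments.

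Second, consider the disjoint union of rooted colored graphs, possibly followed by identifying the roots or making them a clique. By an Ehrenfeucht--Fra\"iss\'e argument, its rank-$q$ type depends only on the numbers of summands of each rank-$q$ type, truncated at $q$.

\begin{lemma}\label{lem:forget}
For every transduction $\Tr$ there are $r,b,c,g_0$ such that the following holds. Let $\Hy$ be a $2t$-uniform hypergraph with $n$ vertices, maximum degree at most $\Delta$, and girth greater than $g_0$. Let $H\in\Tr(G(\Hy))$ be $K_{t,t}$-free. Then there are a $b$-coloring of $V(\Hy)$, a set $W$ of $O_{\Tr,t,\Delta}(1)$ vertices, and a set $Q$ containing all but at most $cn$ of the monochromatic hyperedges, such that every edge of $H$ between copies of $u,v\notin W$ satisfies $\operatorname{dist}_{\Hy-Q}(u,v)\le r$.
\end{lemma}
\begin{proof}
Fix the coloring of $G=G(\Hy)$ that produces $H$. We may assume that $\eta_{ij}(x,y)$ implies $\nu_i(x)\wedge\nu_j(y)$. Take $\rho,q$ as above, and put $r=2\rho+1$, $R=r+\rho$, and $g_0=2R+2$. We may assume $q\ge r$.

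If $\operatorname{dist}(u,v)>r$, then the truth of $\eta_{ij}(u,v)$ depends only on the rank-$q$ types of the $\rho$-balls around $u$ and $v$. Let $D=O_{r,t,\Delta}(1)$ bound the sizes of $r$-balls. Let $W$ consist of the vertices whose type occurs fewer than $t+tD$ times. If $u,v\notin W$, we can find $t$ vertices of the type of $u$, and $t$ vertices of the type of $v$ at distance greater than $r$ from all of them. So an edge of $H$ between copies of $u,v\notin W$ forces $\operatorname{dist}(u,v)\le r$.

Color each vertex $x$ by the rank-$(q+1)$ type of its $R$-ball, rooted at $x$. Let $b$ be the number of rank-$(q+1)$ types of rooted colored graphs. By the girth assumption, the ball is obtained by gluing at $x$ one piece for each hyperedge $e\ni x$. Let the \emph{branch} $B(x,e)$ be the gluing of all pieces except that of $e$. Its type equals the color of $x$, unless the type of the omitted piece occurs at most $q+1$ times at $x$. There are at most $c=(q+1)b$ such exceptional hyperedges at each vertex. Let $Q$ be the set of monochromatic hyperedges that are exceptional at none of their vertices.

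Suppose that $\eta_{ij}(u,v)$ holds and that a shortest path from $u$ to $v$, of length at most $r$, uses some $e\in Q$. Let $U$ be the set of vertices within distance $R$ of $e$. Then $G[U]$ is the disjoint union of $2t$ branches of the same rank-$(q+1)$ type, with their roots made a clique. The vertices $u,v$ lie in different branches.

In each of $t$ branches, choose a vertex that has there the same rank-$q$ type as $u$ has in its branch. In the other $t$ branches do the same for $v$. Since $q\geq r$, the chosen vertices are within distance $r$ of $e$, so their $\rho$-balls lie in $U$. Each of the $t^2$ resulting pairs has the same rank-$q$ type in $G[U]$ as $(u,v)$, so it satisfies $\eta_{ij}$. This gives a $K_{t,t}$ in $H$, a contradiction.
\end{proof}

The next proof combines the random construction of Erd\H os and Hajnal \cite{EH} with a counting argument.

\begin{lemma}\label{lem:random}
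For all transductions $\Tr,\Tr'$ and positive integers $t,g,k$, there are arbitrarily large hypergraphs $\Hy$ of girth greater than $g$ such that $G=G(\Hy)$ has rankwidth greater than $k$, and no $K_{t,t}$-free $H\in\Tr(G)$ has a graph isomorphic to $G$ in $\Tr'(H)$.
\end{lemma}
\begin{proof}
Take $r,b,c,g_0$ from Lemma~\ref{lem:forget}, and assume $g\ge\max(g_0,4)$. Put $s=2t$, let $d$ be a large integer, and put $\Delta=8s^2d^2$ and $m=dn$. Asymptotic notation refers to $n\to\infty$ with all other parameters fixed.

Choose a sequence $\omega$ of $m$ independent uniform tuples from $[n]^s$. Delete each tuple that repeats a vertex, lies on a cycle of length at most $g$, or contains a vertex occurring in more than $\Delta$ tuples. The remaining tuples form a hypergraph $\Hy(\omega)$. The expected number of deletions of the first two kinds is $O(1)$. For the third kind it is at most $ms\cdot sd/\Delta=n/8$, by Markov's inequality. So, for large $n$, with probability at least $3/4$ at most $n$ tuples are deleted.

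Under a fixed $b$-coloring, each tuple is monochromatic with probability at least $b^{1-s}$. By the Chernoff bound, the probability that some $b$-coloring has fewer than $mb^{1-s}/2$ monochromatic tuples is at most $b^n\exp(-mb^{1-s}/8)$. Hence, for large $d$, at least half of all sequences $\omega$ are \emph{typical}: at most $n$ tuples are deleted, and each $b$-coloring of $\Hy(\omega)$ has at least $(c+2)n$ monochromatic hyperedges.

Let $\omega$ be typical and let $G=G(\Hy(\omega))$. As the girth exceeds $4$, the hyperedges are the maximal cliques of $G$ of size at least two, and $G$ is $K_{s,s}$-free. It has at least $(d-1)n$ edges. The $K_{s,s}$-free graphs of rankwidth at most $k$ have bounded treewidth \cite{GW}, and hence bounded average degree. So $G$ has rankwidth greater than $k$ if $d$ is large enough.

We now count the typical $\omega$ for which some $K_{t,t}$-free $H\in\Tr(G)$ has a copy of $G$ in $\Tr'(H)$. For such $\omega$, Lemma~\ref{lem:forget} gives a set $Q$ with $|Q|\ge2n$. Let $J$ be the set of positions of $2n$ hyperedges of $Q$. Then $\omega$ is determined by the following data.
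\begin{itemize}[nosep]
\item The set $J$ and the positions of the deleted tuples: $2^{O(n)}$ choices.
\item The tuples at positions outside $J$: $n^{s(m-2n)}$ choices.
\item The graph $H$: $2^{O(n)}$ choices. Indeed, each edge of $H$ meets a copy of one of the $O(1)$ vertices of $W$, or joins copies of vertices at distance at most $r$ in the bounded-degree hypergraph specified so far.
\item A member of $\Tr'(H)$ and an isomorphism from it to $G$: $2^{O(n)}\,n!$ choices.
\item The tuples at positions in $J$. Each is an ordering of a maximal clique of $G$, so there are at most $(m\cdot s!)^{2n}$ choices.
\end{itemize}
The product is at most $2^{O(n)}n^{sm-(2s-3)n}=o(n^{sm})$. So for large $n$ some typical $\omega$ is not counted, and $\Hy(\omega)$ is as required.
\end{proof}

\begin{lemma}\label{lem:small}
For every transduction $\Tr$ there is $k$ such that for every $N$ there is $g$ with the following property: if $\Hy$ has girth greater than $g$, then each graph in $\Tr(G(\Hy))$ with at most $N$ vertices has rankwidth at most $k$.
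\end{lemma}
\begin{proof}
Let $U$ be the union of the $\rho$-balls around the at most $N$ vertices whose copies form the output. By locality, the output is obtained from $G(\Hy)[U]$ by one of finitely many transductions depending only on $\Tr$. The components of $G(\Hy)[U]$ have diameter at most $(2\rho+1)N$. So, for large $g$, the hypergraph induced on $U$ has no cycle. Then every block of $G(\Hy)[U]$ is a clique, and this graph has rankwidth at most $1$. Transductions preserve bounded rankwidth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Enumerate all triples $(\Tr_i,\Tr_i',t_i)$ of two transductions and a positive integer. Let $k_i$ be given by Lemma~\ref{lem:small} for $\Tr_i'\circ\Tr_i$. Choose $G_i=G(\Hy_i)$ successively by Lemma~\ref{lem:random} for the $i$th triple, so that:
\begin{itemize}[nosep]
\item $G_i$ has rankwidth greater than $k_i$;
\item $G_i$ has more vertices than any output of $\Tr_i'\circ\Tr_i$ on $G_1,\dots,G_{i-1}$;
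\item the girth of $\Hy_i$ exceeds $i$ and, for each $j<i$, exceeds the bound of Lemma~\ref{lem:small} for $\Tr_j'\circ\Tr_j$ and $N=|V(G_j)|$.
\end{itemize}
Let $\Cc=\{G_i:i\ge1\}$. The incidence graphs of the $\Hy_i$ have girth tending to infinity, so they form a nowhere dense class. This class transduces $\Cc$, so $\Cc$ is monadically stable.

Suppose that a $K_{t,t}$-free class $\Dd$ satisfies $\Dd\subseteq\Tr(\Cc)$ and $\Cc\subseteq\Tr'(\Dd)$, and let $(\Tr,\Tr',t)$ be the $i$th triple. Then a copy of $G_i$ belongs to $\Tr'(H)$ for some $j$ and some $K_{t,t}$-free $H\in\Tr(G_j)$. The number of vertices rules out $j<i$, the rankwidth rules out $j>i$, and Lemma~\ref{lem:random} rules out $j=i$.
\end{proof}

The refined sparsification conjecture thus fails for the property of being a transduction of $\Cc$. After adding loops, $\Cc$ is an existential positive transduction of the incidence graphs, so it is co-matching-free by \cite[Theorem 1.8]{MS}. Hence the refined existential positive conjecture \cite[Conjecture 1.7]{MS} fails as well.

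\section{Conclusion and Perspectives}

Monadically stable classes are exactly the transductions of nowhere dense classes, but finding the sparse class may require imaginaries. Our proof uses compactness and gives no bound on the arity of the frame, and hence none on the exponent of the running time. We do not know whether a nowhere dense encoding can be computed in time $O_\Cc(n^c)$ for an absolute constant $c$, nor whether it can always have $O(n)$ vertices.

Theorem~\ref{thm:counter} also leaves open a weaker conjecture from \cite{BNOS}: a monadically stable class that is not a transduction of a class of bounded expansion should transduce a nowhere dense class of unbounded expansion. Thin frames provide a canonical sparse graph in which to look for such a class.

\end{document}
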